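\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\rr}{\mathfrak r}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bL}{\mathbf L}
\newcommand{\la}{\lambda}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Koszul homology of infinite torus knots]
{Wheel conditions at resonance: Koszul homology of infinite torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

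\begin{abstract}
We compute the Koszul homology of the coefficients of $x(z)^N$, where $x(z)=\sum_{k\ge0}x_kz^k$. This is the algebraic model proposed for the stable $\mathfrak{sl}_N$ homology of the torus knots $T(n,m)$ as $n,m\to\infty$. For every $N\ge2$ we show that the homology is generated by one even and one odd series, subject to finitely many series of relations, and we find its Poincar\'e series. For $N=2$ this proves the presentation and the Rogers--Ramanujan type formula conjectured by Gorsky, Oblomkov and Rasmussen for $T(\infty,\infty)$. The main step is a resolution of the dual of each homology group by subquotients of the polynomial representation of the spherical rational Cherednik algebra at resonance.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a Koszul complex that comes from knot theory. Fix $N\ge2$. Take even variables $x_k$ and odd variables $\xi_k$ $(k\ge0)$, put $x(z)=\sum x_kz^k$ and $\xi(z)=\sum\xi_kz^k$, and define a differential by
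\begin{equation}\label{d}
d\xi(z)=x(z)^N,\qquad dx(z)=0 .
\end{equation}
We call this complex $K$ and its homology $H$. The variables with $k<n$ generate a subcomplex $K_n$. The coefficients of $x(z)^N$ are far from being a regular sequence, and $H$ is nonzero in every homological degree.

Gorsky, Oblomkov and Rasmussen \cite{GOR} conjectured that for $N=2$ the homology of $K_n$ is dual to the stable Khovanov homology of the torus knots $T(n,m)$, $m\to\infty$. The version for $\mathfrak{sl}_N$ is discussed in \cite{GORS}, \cite{GL}. Building on \cite{Ho}, the paper \cite{BGHW} identifies the homology of $K_n$ with the second page of Rasmussen's spectral sequence for these knots.

What this Koszul homology actually is was the subject of further conjectures in \cite{GOR}. The coefficients of
\begin{equation}\label{mu}
\mu(z)=Nx'(z)\xi(z)-x(z)\xi'(z)
\end{equation}
are cycles, and together with the $x_k$ they were conjectured to generate the homology (see \cite{GL} for general $N$). For $N=2$ and $n=\infty$, the defining relations were conjectured to be the coefficients of
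\begin{equation}\label{four}
x(z)^2,\qquad x(z)\mu(z),\qquad x''(z)\mu(z)-x'(z)\mu'(z),\qquad \mu(z)\mu'(z),
\end{equation}
and a Poincar\'e series extending the Rogers--Ramanujan sum was proposed.

The homology in degree zero is well understood. It is the principal subspace of Feigin and Stoyanovsky \cite{FS}, or the arc algebra of a fat point \cite{BMS}. For $N=2$, Bai, Gorsky and Kivinen \cite{BGK} determined it for all $n$ and proved that the coefficients of $\mu(z)$ generate the first homology. We know of no earlier determination of the higher homology of $K$.

We prove the conjectures for $n=\infty$. For every $N$ we show that $x(z)$ and $\mu(z)$ generate $H$, that the relations follow from finitely many series of degree $N$, and we give a formula for the Poincar\'e series. For $N=2$ the relations are exactly \eqref{four}. In the gradings $\deg x_k=Q^{2k+2}T^{2k}$ and $\deg\xi_k=Q^{2k+4}T^{2k+1}$ of \cite{GOR}, the series is
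\begin{equation}\label{kh}
1+\sum_{p\ge1}Q^{2p^2}T^{2p(p-1)}\,\bigl(1+Q^{4p+2}T^{4p-1}\bigr)\,
\frac{\prod_{k=0}^{p-2}(1+Q^{2k+4}T^{2k+1})}{\prod_{k=1}^{p}(1-Q^{2k}T^{2k})}.
\end{equation}
For finite $n$ we obtain the conjectures only in a range of degrees that grows with $n$ (Corollary \ref{finite}). We do not address the identification with knot homology.

The method uses wheel conditions, which also appear in the work of Feigin, Feigin, Jimbo, Miwa and Mukhin \cite{FFJMM}. They realize symmetric polynomials inside a tensor product of vector representations of quantum continuous $\mathfrak{gl}_\infty$. When the parameters are in resonance, the polynomials satisfying the wheel condition form a module of their own; see also \cite{FJMM}. In the rational limit, one such condition says that a polynomial vanishes when $N$ variables coincide. These polynomials form the dual of the degree zero part of $H$.

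To reach all of $H$ we use the whole chain of ideals defined by several wheels, which was introduced by Kasatani \cite{Kas}. Its subquotients are modules over the rational Cherednik algebra. An argument of Etingof, Gorsky and Losev \cite{EGL} then lets us read off their depth at a general point of a stratum. The depth is just large enough for the acyclicity lemma, and we obtain a resolution of the dual of each homology group. This resolution is dual to an approximation complex in the sense of \cite{HSV}. Generators, relations and characters all follow from it.

The plan is as follows.\\
Section 2 describes the dual of $K$ by polynomials.\\
Section 3 introduces the wheel ideals and computes the depth of their subquotients.\\
Section 4 constructs the resolution.\\
Section 5 determines generators and relations.\\
Section 6 computes the characters and completes the case $N=2$.\\
Section 7 lists some remaining questions.

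\section{The Koszul complex}

Here we fix notation, find the shortest cycles, and pass to the dual complex. We work over $\C$. Everything is defined over $\mathbb Q$, so the results hold over $\mathbb Q$ as well.

\subsection{Definition}
Let $K=\C[x_0,x_1,\dots]\otimes\bigwedge[\xi_0,\xi_1,\dots]$, with $d$ the odd derivation \eqref{d}. A monomial has a \emph{length} $p$, the number of factors $x_k$; a \emph{degree} $j$, the number of factors $\xi_k$; and an \emph{index}, the sum of all subscripts. Its \emph{weight} is $m=p+Nj$. The differential preserves weight and index. We write $H_{j,p}$ for the part of $H$ of degree $j$ and length $p$. Duals are graded duals, and $q$ records the index.

The series \eqref{mu} is $\sum_{s\ge1}\mu_sz^{s-1}$, where
\[
\mu_s=\sum_{a+b=s}(Na-b)\,x_a\xi_b .
\]
Clearly $d\mu(z)=0$. Let $\A=\C[x_0,x_1,\dots]\otimes\bigwedge[\mu_1,\mu_2,\dots]$ be the free algebra on these symbols. It maps to the cycles of $K$.

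\begin{lem}\label{short}
The map $\A\to K$ is injective. Every cycle of length $0$ or $1$ lies in its image.
\end{lem}

\begin{proof}
The element $\mu_s+s\,x_0\xi_s$ involves only the $\xi_b$ with $b<s$. Hence the monomials in the $\mu_s$ are independent over $\C[x_0,x_1,\dots]$.

The contractions $\iota_k=\partial/\partial\xi_k$ anticommute with $d$. So a nonzero cycle of degree $j\ge1$ gives nonzero cycles of the same length in all lower degrees. The elements $d\xi_k$ are linearly independent, which settles length $0$.

Consider length $1$. The element $\sum_{a=0}^sc_ax_a\xi_{s-a}$ is a cycle if and only if
\[
c_{a_0}+\dots+c_{a_N}=0\quad\text{whenever}\quad a_0+\dots+a_N=s .
\]
Comparing $(a+1,0,s-a-1,0,\dots)$ with $(a,1,s-a-1,0,\dots)$ gives $c_{a+1}-c_a=c_1-c_0$. It follows that $c_a$ is proportional to $(N+1)a-s$. So the cycle is a multiple of $\mu_s$, and it is zero if $s=0$.

It remains to exclude a cycle $c$ of length $1$ and degree $2$. Write $\iota_kc=\sum_s\alpha_{ks}\mu_s$, and replace each $\xi_b$ in this identity by a new commuting variable $\eta_b$. Multiply by $\eta_k$ and sum over $k$. By antisymmetry of $c$ we get
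\[
\sum_s\Bigl(\sum_k\alpha_{ks}\eta_k\Bigr)\mu_s(x,\eta)=0 .
\]
If $s$ is maximal with some $\alpha_{ks}\ne0$, the coefficient of $x_s$ on the left is $Ns\,\eta_0\sum_k\alpha_{ks}\eta_k\neq0$. So all $\alpha_{ks}$ vanish, and $c=0$.
\end{proof}

\subsection{Functional realization}
Let $\Sym_p$ and $\Alt_j$ be the spaces of symmetric polynomials in $p$ variables and of alternating polynomials in $j$ variables. We write $w^{[N]}$ for the variable $w$ repeated $N$ times.

As in \cite{FS}, we evaluate a functional on $x(z_1)\cdots x(z_p)\,\xi(w_1)\cdots\xi(w_j)$. This identifies the dual of $K$ with the sum of the spaces
\[
C^{j,p}=\Sym_p\otimes\Alt_j .
\]
The transpose of $d$ is $\delta:C^{j,p}\to C^{j+1,p-N}$, given by
\begin{equation}\label{delta}
(\delta f)(z;w_0,\dots,w_j)=\sum_{a=0}^j(-1)^af\bigl(z,w_a^{[N]};w_0,\dots,\widehat{w_a},\dots,w_j\bigr).
\end{equation}
Its cohomology $H^{j,p}$ is dual to $H_{j,p}$.

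In the same way, the dual of $\A$ is the sum over $j\le p$ of the spaces $D^{j,p}=\Sym_{p-j}\otimes\Alt_j$, in variables $(z;v)$. The transpose of $\A\to K$ is
\[
\rho f=\prod_{a=1}^j\bigl(N\partial_{z_a}-\partial_{w_a}\bigr)f\,\Big|_{z_a=w_a=v_a\ (a\le j)} .
\]
It induces $\rho:H^{j,p}\to D^{j,p}$, the transpose of $\A\to H$.

Let $C_m$ and $D_m$ be the parts of weight $m$. We let $g\in\Sym_m$ act on $C_m$ by multiplication by $g(z,w_1^{[N]},\dots,w_j^{[N]})$, and on $D_m$ by multiplication by $g(z,v_1^{[N+1]},\dots,v_j^{[N+1]})$. Both are then finitely generated graded $\Sym_m$-modules.

The map $\delta$ is $\Sym_m$-linear. So is $\rho$, because $N\partial_{z_a}-\partial_{w_a}$ applied to $g(z,w_1^{[N]},\dots)$ vanishes at $z_a=w_a$.

The \emph{diagonal} is the line in $\Spec\Sym_m$ on which all $m$ points coincide. Depth is taken at the origin unless a prime is specified.

\section{Wheel ideals}

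In this section we filter $C_m$ by the number of wheels, and we use the resonance to find the depth of the graded pieces.

\subsection{The filtration}
Let $Z_i\subset\C^m$ be the set of points having $i$ disjoint groups of $N$ equal coordinates. Let $\bJ_i\subset\C[z_1,\dots,z_m]$ be its ideal and let $J_i=\bJ_i\cap\Sym_m$. Thus $J_i=0$ for $i\le0$, and $J_i=\Sym_m$ for $Ni>m$. For $m=p+Ni$ put
\[
\bL_{p,i}=\bJ_{i+1}/\bJ_i,\qquad L_{p,i}=J_{i+1}/J_i=\bL_{p,i}^{\mathfrak S_m}.
\]

By \eqref{delta}, $\delta$ maps $J_{i+1}\otimes\Alt_j$ into $J_i\otimes\Alt_{j+1}$. So the submodules
\[
F_sC^{j,m-Nj}=J_{s-j+1}\otimes\Alt_j
\]
form a finite increasing filtration of the complex $C_m$. With $p=m-Ns$, the complex $\gr_sC_m$ is
\begin{equation}\label{strand}
0\to L_{p,s}\to L_{p,s-1}\otimes\Alt_1\to\dots\to L_{p,0}\otimes\Alt_s\to0 .
\end{equation}
We say that the term $L_{p,i}\otimes\Alt_{s-i}$ is in \emph{position} $i$.

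Away from the diagonal, these objects are built from those of smaller weight. For $m=m'+m''$ with $m',m''>0$, let $U\subset\Spec(\Sym_{m'}\otimes\Sym_{m''})$ be the open set on which the two configurations are disjoint. The map $\pi:U\to\Spec\Sym_m$ is \'etale. As $m'$ varies, its images cover the complement of the diagonal.

\begin{lem}\label{fact}
The transposes of multiplication in $K$ and $\A$ induce isomorphisms
\[
\pi^*C_m\simeq(C_{m'}\otimes C_{m''})|_U,\qquad \pi^*D_m\simeq(D_{m'}\otimes D_{m''})|_U ,
\]
compatible with $\rho$. The first is an isomorphism of filtered complexes.
\end{lem}

\begin{proof}
The transposes divide the variables into two groups. They commute with $\delta$ and $\rho$, because $d$ is a derivation and $\A\to K$ is a homomorphism.

Over $U$, each of the variables $z_a,w_a,v_a$ belongs to exactly one of the two configurations. Hence the pullback of the space of variables is the disjoint union, over all distributions, of the corresponding products. This gives the two isomorphisms.

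A group of equal coordinates cannot be divided between the two configurations. So $Z_i$ pulls back to the union of the sets $Z_{i'}\times Z_{i''}$ with $i'+i''=i$. Splitting both filtrations as filtrations of vector spaces, one sees that the ideal of this union is
\[
\bigcap_{i'+i''=i}\bigl(J_{i'}\otimes\Sym+\Sym\otimes J_{i''}\bigr)=\sum_{k'+k''=i-1}J_{k'+1}\otimes J_{k''+1}.
\]
This is the claim about filtrations.
\end{proof}

The last formula holds equally for the ideals $\bJ_i$, and for more than two groups.

\subsection{Resonance}
Take $(k,r)=(N-1,2)$ in the resonance condition of \cite{FFJMM} and pass to the rational limit. The algebra acting on $\Sym_m$ becomes the spherical part of the rational Cherednik algebra of $\mathfrak S_m$ with parameter $1/N$. The full algebra is generated by $\mathfrak S_m$, the variables $z_a$, and the Dunkl operators
\[
\partial_{z_a}-\frac1N\sum_{b\ne a}\frac{1-s_{ab}}{z_a-z_b}.
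\]
Let $\cO$ be its category of lowest weight modules, with standard modules $\Delta(\la)$ and simple modules $L(\la)$. The polynomial ring is $\Delta((m))$. Let $\nu_p$ be the partition $(N-1,\dots,N-1,b)$ of $p$ with $0\le b<N-1$. We use three known facts.

\begin{itemize}
\item[(a)] The ideals $\bJ_i$ are submodules, and $\bL_{p,i}\simeq L(\nu_p+(Ni))$, where $Ni$ is added to the first part (\cite[Theorem 5.10]{ES}; see also \cite{Fe}).
\item[(b)] The support in $\C^m$ of a nonzero object of $\cO$ is one of the nonempty sets $Z_i$ (\cite{BE}, \cite{W}).
\item[(c)] For $M\in\cO$, each $\C[z]$-module $\Ext^k_{\C[z]}(M,\C[z])$ carries the structure of an object of $\cO$ (\cite[Section 4.1]{GGOR}, \cite[Section 3]{EGL}).
\end{itemize}
In (c), right modules are turned into left modules by the anti-involution that fixes the $z_a$.

For $p=aN+b$ with $0\le b<N$, put
\[
e(p)=2a+b .
\]

\begin{prop}\label{depth}
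We have $\depth L_{p,i}\ge e(p)+i$.
\end{prop}

\begin{proof}
Let $m=p+Ni$, and let $k$ be the projective dimension of $\bL_{p,i}$ over $\C[z]$. Then $\Ext^k(\bL_{p,i},\C[z])\ne0$. By (b) and (c), its support contains the smallest nonempty stratum $Z_{a+i}$. So $k$ equals the projective dimension at a general point of $Z_{a+i}$.

At such a point the coordinates form $a+i$ groups of size $N$ and $b$ groups of size one, at distinct places. Let $\mathfrak a\subset\C[z_1,\dots,z_N]$ be the ideal of the line $z_1=\dots=z_N$. By the formula in the proof of Lemma \ref{fact}, $\bL_{p,i}$ is locally a direct sum of exterior tensor products. Each product has $i$ factors $\C[z_1,\dots,z_N]/\mathfrak a$, $a$ factors $\mathfrak a$, and $b$ free factors.

The first two kinds of factor have projective dimensions $N-1$ and $N-2$. Therefore $k=i(N-1)+a(N-2)$, and
\[
\depth\bL_{p,i}=m-k=i+2a+b .
\]
Finally, $L_{p,i}$ is a direct summand of $\bL_{p,i}$ over $\Sym_m$, and depth is unchanged by a finite extension of graded rings.
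\end{proof}

\section{The resolution}

We now show that \eqref{strand} has homology only at its right end. We need two facts from commutative algebra; see \cite{PS}, \cite{BH}.

\begin{lem}\label{ca}
Let all modules be finitely generated and graded over $\Sym_m$.

{\rm(i)} Let $0\to E_s\to\dots\to E_0$ be a complex with $\depth E_i\ge i+1$ for $i\ge1$. If its homology in positive positions is supported on the diagonal, then that homology is zero.

{\rm(ii)} If $T$ is supported on the diagonal, then $\Ext^k(T,M)=0$ for $k<\depth M-1$.
\end{lem}

\begin{proof}
The acyclicity lemma of Peskine and Szpiro concerns such a complex over a local ring. It says that the homology in positive positions vanishes if it has finite length and $\depth E_i\ge i$ for all $i$. Localization at the prime of the diagonal lowers depth by at most one. So we may apply the lemma first at this prime, and then at the origin. This proves (i).

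Part (ii) is Ischebeck's inequality, since $\dim T\le1$.
\end{proof}

\begin{thm}\label{res}
For all $p,j\ge0$ there is an exact sequence of graded $\Sym_{p+Nj}$-modules
\[
0\to L_{p,j}\to L_{p,j-1}\otimes\Alt_1\to\dots\to L_{p,0}\otimes\Alt_j\to H^{j,p}\to0 .
\]
In particular, $\depth H^{j,p}\ge e(p)$.
\end{thm}

\begin{proof}
We first prove, by induction on $m=p+Ns$, that \eqref{strand} has no homology in positive positions.

Suppose $p=0$. Restriction to $(u_1^{[N]},\dots,u_i^{[N]})$ multiplies each power sum by $N$, so it identifies $L_{0,i}$ with $\Sym_i$. Then \eqref{strand} is dual to the degree $s$ part of the standard Koszul complex $S(V)\otimes\bigwedge V$, where $V$ is the span of the $\xi_k$. It is exact for $s>0$.

Suppose $p\ge1$. By Lemma \ref{fact}, the pullback of $\gr C_m$ to $U$ is $(\gr C_{m'}\otimes\gr C_{m''})|_U$, and positions add. By the induction hypothesis and the K\"unneth formula, the homology in positive positions is supported on the diagonal. The module $\Alt_{s-i}$ is free over $\Sym_{s-i}$, so Proposition \ref{depth} gives
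\begin{equation}\label{terms}
\depth\bigl(L_{p,i}\otimes\Alt_{s-i}\bigr)\ge e(p)+s\ge i+1 .
\end{equation}
Lemma \ref{ca}(i) completes the induction.

Thus $\gr_sC_m$ has cohomology only in degree $s$. A higher differential in the spectral sequence of the filtration raises the degree and lowers $s$, so it is zero. Hence $H^j(C_m)\simeq H^j(\gr_jC_m)$, which is the exact sequence of the theorem.

This resolution has length $j$, and its terms have depth at least $e(p)+j$. (This is \eqref{terms}, whose first inequality also holds for $p=0$.) The depth lemma gives the last assertion.
\end{proof}

\begin{rem}
For $N=2$ we have $e(p)=p$. The next theorem embeds $H^{j,p}$ in $D^{j,p}$, which has dimension $p$. So in this case all the modules $H^{j,p}$ are Cohen--Macaulay.
\end{rem}

\section{Generators and relations}

The depth bound says that nothing new can appear on the diagonal, except in a few small lengths. We use this twice.

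\subsection{Generators}

\begin{thm}\label{gen}
For every $N\ge2$, the algebra $H$ is generated by the classes of the $x_k$ and the $\mu_s$.
\end{thm}

\begin{proof}
We show by induction on $m=p+Nj$ that $\rho:H^{j,p}\to D^{j,p}$ is injective. For $p\le1$ this follows from Lemma \ref{short}.

Let $p\ge2$. By Lemma \ref{fact}, the pullback of $\rho$ to $U$ is the tensor product of the maps $\rho$ in weights $m'$ and $m''$, which are injective. So the kernel $T$ is supported on the diagonal. Since $p\ge2$ we have $e(p)\ge2$. By Theorem \ref{res} and Lemma \ref{ca}(ii), there is no nonzero map $T\to H^{j,p}$. Hence $T=0$.
\end{proof}

From now on we regard $H^{j,p}$ as a submodule of $D^{j,p}$.

\begin{cor}\label{finite}
In indices less than $n$, the homology of $K_n$ is spanned by monomials in the $x_k$ and $\mu_s$, and it coincides with $H$.
\end{cor}

\begin{proof}
The complexes $K_n$ and $K$ agree in these indices.
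\end{proof}

\subsection{Relations}
Let $\rr$ be the kernel of $\A\to H$, and let $\rr_p$ be its part of length $p$. Let $\partial$ be the derivation of $K$ and of $\A$ that differentiates the generating series. It commutes with $d$, so it preserves $\rr$.

\begin{thm}\label{rel}
The ideal $\rr$ is generated by $\rr_N$, and $\rr_N$ is a finitely generated $\C[\partial]$-module.
\end{thm}

\begin{proof}
Boundaries have length at least $N$, and $\A\to K$ is injective. Hence
\begin{equation}\label{low}
\rr_p=0,\qquad H^{j,p}=D^{j,p}\qquad(p<N).
\end{equation}

The dual of $\rr_N$ is $B=\bigoplus_{j\le N}D^{j,N}/H^{j,N}$. We claim that $B$ is supported on the diagonal. Over $U$, the length $N$ is divided between two parts of positive weight. Each part has positive length, because $D^{j,0}=0$ for $j>0$. So both lengths are less than $N$, and the claim follows from \eqref{low} and Lemma \ref{fact}.

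It follows that the graded pieces of $\rr_N$ have bounded dimension. Since $\partial$ is injective on $\A$ in positive length, $\rr_N$ is finitely generated over $\C[\partial]$.

Let $G\subset D$ be the annihilator of the ideal generated by $\rr_N$. It contains each $H^{j,p}$, and we must prove that $G^{j,p}=H^{j,p}$. By definition, $G$ is the kernel of the transpose
\[
\theta:D\to B\otimes D
\]
of the multiplication $\rr_N\otimes\A\to\A$. This map is $\Sym_m$-linear in weight $m$.

Because $B$ is supported on the diagonal, over $U$ its variables all belong to one of the two configurations. So Lemma \ref{fact} identifies $\pi^*\theta$ with the pair $(\theta\otimes1,\,1\otimes\theta)$, and therefore
\[
\pi^*G_m\simeq(G_{m'}\otimes G_{m''})|_U .
\]
By induction on $m$, we may thus assume that $T=G^{j,p}/H^{j,p}$ is supported on the diagonal.

If $e(p)\le2$, then $p<N$ or $p=N$. In these cases $T=0$, by \eqref{low} and by the definition of $G$.

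If $e(p)\ge3$, then $\Ext^1(T,H^{j,p})=0$ by Theorem \ref{res} and Lemma \ref{ca}(ii). So $T$ embeds in $G^{j,p}\subset D^{j,p}$. But $D^{j,p}$ is free over $\Sym_{p-j}\otimes\Sym_j$, so each of its nonzero $\Sym_m$-submodules has dimension $p\ge3$. Hence $T=0$.
\end{proof}

\section{Characters}

In this section we evaluate
\[
P_N(X,t,q)=\sum_{p,j\ge0}X^pt^j\operatorname{ch}_qH_{j,p}.
\]
The knot gradings correspond to $X=Q^2$, $t=Q^{2N}T$, $q=Q^2T^2$. We write $(a)_n=\prod_{k=0}^{n-1}(1-aq^k)$, and follow \cite{M} for symmetric functions, which are taken in variables $u=(u_1,u_2,\dots)$.

\subsection{General $N$}
Put $\ell_{p,i}=\operatorname{ch}_qL_{p,i}$. Since $\sum_jt^j\operatorname{ch}_q\Alt_j=(-t)_\infty$, Theorem \ref{res} gives
\begin{equation}\label{euler}
P_N(X,t,q)=(-t)_\infty\sum_{p,i\ge0}X^p(-t)^i\,\ell_{p,i}.
\end{equation}

For a partition $\la$ of $m$, let $\kappa(\la)=n(\la')-n(\la)$ be the sum of its contents, and let $h(\square)$ denote hook length. Define a linear functional on symmetric functions by
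\[
\Phi(s_\la)=\frac{q^{\,n(\la)+\left(\binom m2-\kappa(\la)\right)/N}}{\prod_{\square\in\la}\bigl(1-q^{h(\square)}\bigr)} .
\]

\begin{thm}\label{char}
For every $N\ge2$,
\[
P_N(X,t,q)=(-t)_\infty\;\Phi\left(\prod_{a\ge1}\frac{1-X^Nu_a^N}{(1-Xu_a)(1+tu_a^N)}\right).
\]
\end{thm}

\begin{proof}
Identify the Grothendieck group of $\cO$ with the symmetric functions of degree $m$, by $[\Delta(\la)]=s_\la$. Grade modules by the Euler element, shifted so that it gives the usual degree on the polynomial ring. The lowest weight space of $\Delta(\la)$ then has degree $\bigl(\binom m2-\kappa(\la)\bigr)/N$. The graded multiplicity of $\la$ in $\C[z_1,\dots,z_m]$ is $s_\la(1,q,q^2,\dots)$. So $\Delta(\la)^{\mathfrak S_m}$ has character $\Phi(s_\la)$, and by additivity $\ell_{p,i}=\Phi([\bL_{p,i}])$.

The category $\cO$ is equivalent to the category of modules over the $q$-Schur algebra of degree $m$ in quantum characteristic $N$, with $\Delta(\la)$ corresponding to the Weyl module of character $s_\la$ (\cite{R}, \cite{Lo}). The Steinberg tensor product theorem \cite{Do} therefore gives
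\[
[L(\nu+N\la)]=[L(\nu)]\,s_\la(u_1^N,u_2^N,\dots)
\]
whenever all differences $\nu_a-\nu_{a+1}$ are less than $N$. By (a), we get $[\bL_{p,i}]=g_p\,h_i(u^N)$, where $g_p=[L(\nu_p)]$.

The modules $\bL_{m-Ni,i}$ are the composition factors of $\Delta((m))$, so $h_m=\sum_ig_{m-Ni}h_i(u^N)$. This means that
\[
\sum_pg_pX^p=\prod_a\frac{1-X^Nu_a^N}{1-Xu_a}.
\]
Substituting in \eqref{euler} gives the formula.
\end{proof}

\subsection{The case $N=2$}
For $N=2$ the coefficient of each power of $X$ is a product.

\begin{thm}\label{two}
We have
\[
P_2(X,t,q)=1+\sum_{p\ge1}X^p\,q^{p(p-1)}\,\frac{(-t)_{p-1}\,(1+tq^{2p-1})}{(q)_p}.
\]
\end{thm}

\begin{proof}
The terms with $p\le1$ are given by Lemma \ref{short}. For $p\ge2$ we show that
\begin{equation}\label{ell}
\ell_{p,i}=\frac{q^{(p-1)(p+i)}}{(q)_p}\left(\frac1{(q)_i}-\frac{q^p}{(q)_{i-1}}\right),
\end{equation}
where $1/(q)_{-1}=0$. By Euler's identity, this gives
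\[
\sum_i\ell_{p,i}Y^i=\frac{q^{p(p-1)}\,(1-Yq^{2p-1})}{(q)_p\,(Yq^{p-1})_\infty},
\]
and the theorem then follows from \eqref{euler}.

For odd $r\ge1$ put
\[
c_{r,b}=\frac{(-1)^bq^{b(r-b)/2}}{(q)_b(q)_{r-b}},\qquad
S_r(w)=\sum_{b=0}^r\frac{c_{r,b}\,q^b}{1-wq^b},\qquad \sigma_r=S_r(0),
\]
and put $S_{-1}=0$, $\sigma_{-1}=0$. Since $c_{r,r-b}=-c_{r,b}$, we have
\begin{equation}\label{inf}
S_r(w)=q^{-r}\sigma_r\,w^{-2}+O(w^{-3})\qquad(w\to\infty).
\end{equation}
Apply $\Phi$ to the expansion $h_i(u^2)=\sum_{b=0}^i(-1)^bs_{(2i-b,b)}$. With $r=2i+1$, the result is $\sum_{b\le i}c_{r,b}(q^b-q^{r-b})=\sigma_r$. On the other hand it equals $\ell_{0,i}$, and $L_{0,i}=\Sym_i$. Thus
\begin{equation}\label{sigma}
\sigma_{2i+1}=1/(q)_i .
\end{equation}

For $N=2$ we have $g_p=e_p$, the elementary symmetric function. We use the Cauchy identity for supersymmetric Schur functions in the even variables $\pm\sqrt Y$ and the odd variable $X$, together with their factorization formula \cite[Chapter I]{M}. Up to terms of degree at most one in $X$, it gives
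\[
\prod_a\frac{1+Xu_a}{1-Yu_a^2}\equiv(X^2-Y)\sum_{s,k\ge0}Y^sX^k\sum_{b=0}^s(-1)^bs_{(2s-b+1,\,b+1,\,1^k)} .
\]
Let $\tau(s,k)$ be the value of $\Phi$ on the inner sum, and put $\tau(-1,k)=0$. Then $\ell_{p,i}=\tau(i,p-2)-\tau(i-1,p)$ for $p\ge2$.

With $r=2s+1$ and $w=q^{k+1}$, the definition of $\Phi$ gives
\[
(-1)^b\,\Phi\bigl(s_{(2s-b+1,b+1,1^k)}\bigr)=\frac{q^{(k+1)(s+k+2)}}{(q)_k}\,c_{r,b}\left(\frac{q^b}{1-wq^b}-\frac{q^{r-b}}{1-wq^{r-b}}\right).
\]
Summing over $b\le s$, we get $\tau(s,k)=q^{(k+1)(s+k+2)}S_{2s+1}(q^{k+1})/(q)_k$. Now take $r=2i+1$. We obtain
\[
\ell_{p,i}=\frac{q^{(p-1)(p+i)}}{(q)_p}\,R(q^p),\qquad
R(y)=(1-y)(1-y/q)\,S_r(y/q)-y^3q^r\,S_{r-2}(yq).
\]

The only possible poles of $R$ are simple poles at $y=q^{1-b}$, $2\le b\le r$. They cancel between the two terms, because
\[
(1-q^{1-b})(1-q^{-b})\,q^b\,c_{r,b}=q^{r+1-2b}\,c_{r-2,b-2}.
\]
So $R$ is a polynomial. By \eqref{inf} it has degree at most one, and its linear coefficient is $-\sigma_{r-2}$. Also $R(0)=\sigma_r$. Together with \eqref{sigma}, this proves \eqref{ell}.
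\end{proof}

In the knot gradings, Theorem \ref{two} is formula \eqref{kh}. At $t=0$ it reduces to the Rogers--Ramanujan sum $\sum_pX^pq^{p(p-1)}/(q)_p$.

\begin{cor}
For $N=2$, the algebra $H$ is the quotient of $\A$ by the ideal generated by the coefficients of the four series \eqref{four}.
\end{cor}

\begin{proof}
The four series are boundaries:
\[
x^2=d\xi,\qquad x\mu=-d(\xi\xi'),\qquad x''\mu-x'\mu'=\tfrac12\,d(\xi'\xi''),\qquad \mu\mu'=d(\xi\xi'\xi'').
\]
By Theorems \ref{gen} and \ref{rel}, it is enough to show that their coefficients span $\rr_2$. Their annihilator in $D^{j,2}$ is as follows.

For $j=0$ it is $(z_1-z_2)^2\Sym_2$, with character $q^2/(q)_2$.

For $j=1$ it consists of the polynomials $(z-v)g(z,v)$ such that $(3\partial_z-\partial_v)g=0$ at $z=v$. Since $\mu_s$ is the coefficient of $v^{s-1}$, the character is
\[
q^2\left(\frac1{(1-q)^2}-\frac q{1-q}\right)=\frac{q^2(1+q^3)}{(q)_2}.
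\]

For $j=2$ it is $(v_1-v_2)^3\Sym_2$, with character $q^5/(q)_2$.

The total is $q^2(1+t)(1+tq^3)/(q)_2$. This is the coefficient of $X^2$ in Theorem \ref{two}, so the annihilator equals $\bigoplus_jH^{j,2}$.
\end{proof}

\section{Further directions}

The main question left is the case of finite $n$. There the variables $w_a$ are taken modulo $w_a^n$. The terms of \eqref{strand} then lose depth, and Lemma \ref{ca} no longer applies. One may try instead to filter by the ideals of wheels placed at the origin, which should be modules over a Cherednik algebra of type $B$.

For $N\ge3$, Theorem \ref{char} gives each coefficient of $P_N$ as a finite alternating sum of hook products. A manifestly positive formula extending the Andrews--Gordon sum would be of interest, as would explicit series spanning $\rr_N$.

Finally, $\C[x]/(x^N)$ is the first of a family of complete intersections whose arc algebras are conjectured to compute the Schur indices of Argyres--Douglas theories \cite{KLS}. Their Koszul complexes have functional realizations like that of Section 2, but we know no analogue of Proposition \ref{depth} for them.

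\end{document}
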